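# ON THE RATE OF POLYNOMIAL APPROXIMATION ON ARBITRARY COMPACT SETS IN THE PLANE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative form of Mergelyan's theorem which holds, with an absolute constant, on every compact set in the plane. On every compact set without interior points it gives the exact order of approximation of the Hölder classes, up to a constant factor in the degree. As an application we solve Newman's problem of describing the arcs on which Jackson's theorem is valid.

## 1. Introduction and Main Results

Let $K\subset\mathbb C$ be an infinite compact set with interior $K^\circ$, and let $A(K)$ consist of the functions continuous on $K$ and analytic in $K^\circ$. We write $\mathcal P_n$ for the polynomials of degree at most $n$, $\|\cdot\|_K$ for the uniform norm on $K$, and
$$E_n(f,K):=\min_{P\in\mathcal P_n}\|f-P\|_K .$$
For $0<\alpha\le1$ let $H^\alpha(K)$ be the set of $f\in A(K)$ with $|f(z)-f(\zeta)|\le|z-\zeta|^\alpha$ on $K$, and put
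$$E_n(H^\alpha,K):=\sup_{f\in H^\alpha(K)}E_n(f,K).$$

By Jackson's theorem, for $K=[-1,1]$,
$$E_n(H^1,K)=O(1/n).\tag{1.1}$$
By the theorems of Lavrentiev and Mergelyan [13], $E_n(f,K)\to0$ for all $f\in A(K)$ if and only if $\mathbb C\setminus K$ is connected. We ask how fast this convergence is on a given set $K$.

For continua there is a large theory in which the error is estimated through the level lines of the exterior conformal mapping; see [13], [8], [2], [3]. Newman [15] asked which Jordan arcs satisfy (1.1); see [11] for smooth arcs and [12] for later work. Much less is known for sets with infinitely many components. Białas-Cież and Eggink [4] proved a Jackson-type inequality for smooth functions when the Green function has power bounds from above and below. To our knowledge, the order of $E_n(H^\alpha,K)$ has not been found for general sets.

The Green function cannot give the answer in general.

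**Example 1.** Let $r_j\downarrow0$, and let $K$ consist of $0$ and the roots of the equations $z^{N_j}=r_j^{N_j}$. Summing $z(\bar z-P(z))$ over the $j$-th group of roots gives $E_n(\bar z,K)\ge r_j$ for $n<N_j-1$. Thus convergence can be arbitrarily slow on a set of zero capacity.

We use instead the polynomial analogue of the Ahlfors problem (cf. [9]). For $w\in\mathbb C$ set
$$\rho_n(w):=\min\{\|P\|_K:\ P\in\mathcal P_n,\ P(w)=0,\ P'(w)=1\},$$
$$\rho_n(K):=\sup_{w\in\mathbb C\setminus K^\circ}\rho_n(w).$$
So $1/\rho_n(w)$ is the best constant in the Bernstein inequality at $w$ for polynomials vanishing at $w$. The number $\rho_n(K)$ is finite for $n\ge2$. It tends to zero exactly when $\mathbb C\setminus K$ is connected (Lemma 5).

Let $\omega$ be a concave nondecreasing function on $[0,\infty)$ with $\omega(0)=\omega(+0)=0$.

**Theorem 1.** *Let $f\in A(K)$ satisfy $|f(z)-f(\zeta)|\le\omega(|z-\zeta|)$ for $z,\zeta\in K$. Then*
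$$E_{2n}(f,K)\le C\,\omega(\rho_n(K))\qquad(n\ge2),\tag{1.2}$$
*where $C$ is an absolute constant.*

**Theorem 2.** *Let $K^\circ=\emptyset$, $0<\alpha\le1$, and $m=\lceil1/\alpha\rceil$. Then*
$$E_n(H^\alpha,K)\ge c\,\rho_{(4m+2)n}(K)^\alpha\qquad(n\ge1),\tag{1.3}$$
*where $c>0$ depends only on $\alpha$.*

In particular, for every $K$ without interior points,
$$c\,\rho_{12n}(K)\le E_{2n}(H^1,K)\le C\,\rho_n(K)$$
with absolute constants. Neither connectedness nor regularity of $K$ is assumed. For sets with interior points we claim only the upper bound (1.2).

**Example 2.** Let $K$ be a disconnected Julia set of a quadratic polynomial $T$. Let $T_k$ be the $k$-th iterate and $\lambda_k:=\min_K|T_k'|$. Then $E_n(H^\alpha,K)$ is of exact order $\lambda_k^{-\alpha}$ for $2^k\le n<2^{k+1}$. This is verified in Section 5.

Now let $K$ be a continuum with connected complement. Let $\Psi$ map $\{|\tau|>1\}$ conformally onto the complement, with $\Psi(\infty)=\infty$.

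**Theorem 3.** *For $0<\alpha,\beta\le1$, the relation $E_n(H^\alpha,K)=O(n^{-\alpha\beta})$ holds if and only if $\Psi$ satisfies a Hölder condition of order $\beta$ in $\{1<|\tau|<2\}$. In that case $E_n(f,K)=O(\omega(n^{-\beta}))$ for every $f$ as in Theorem 1.*

For Jordan domains this overlaps with results of [2], [3], [8]. Here the continuum is arbitrary.

Call a Jordan arc satisfying (1.1) a *Jackson arc*. Theorem 3 with $\alpha=\beta=1$ answers Newman's question: **an arc is a Jackson arc if and only if $\Psi'$ is bounded.**

When endpoints play no role, this criterion has a Euclidean form. Let $\Gamma$ be a closed Jordan curve. It is *chord-arc* if the shorter arc between any two of its points has length at most a constant times their distance. Let $\kappa(x,y,z)$ be the Menger curvature, that is, the reciprocal of the radius of the circle through $x,y,z$. Let $\theta(z,r)$ be the angular measure of the part of the circle $\{|x-z|=r\}$ lying inside $\Gamma$. Put
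$$\kappa^2(z):=\int_\Gamma\int_\Gamma\kappa(x,y,z)^2\,|dx|\,|dy|,\qquad X(z,\delta):=\int_\delta^1\frac{\theta(z,r)-\pi}{r}\,dr .$$

**Theorem 4.** *The following are equivalent.*

*(a) Every subarc of $\Gamma$ is a Jackson arc.*

*(b) The conformal mappings onto the interior and the exterior of $\Gamma$ (the latter fixing $\infty$) have bounded derivatives.*

*(c) $\Gamma$ is chord-arc, and*
$$\sup_{z\in\Gamma}\kappa^2(z)<\infty,\qquad \sup_{z\in\Gamma,\ 0<\delta<1}|X(z,\delta)|<\infty.\tag{1.4}$$

**Example 3.** Let a $C^1$ curve coincide near $0$ with the graph of $|x|/\log(1/|x|)$. Then $\theta(0,r)-\pi$ has constant sign and is of order $1/\log(1/r)$. So (1.4) fails, and the curve contains an arc which is not a Jackson arc.

The proof of Theorem 1 follows the scheme of Mergelyan, Dzyadyk and Dyn'kin (see [13], [3], [8]), in which the Cauchy kernel in the Cauchy–Green formula is replaced by a polynomial kernel. The classical kernels are built from conformal mappings. Our new step, Lemma 3, obtains a kernel on any compact set by duality. The idea of combining Tolsa's estimates with an identity such as (2.2) comes from the proofs of Thomson's theorem by Brennan [6] and by Aleman, Richter and Sundberg [1].

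We write $D(w,r)$ for an open disc, $d(w):=\operatorname{dist}(w,K)$, and $dA$ for area. The symbol $a\preceq b$ means $a\le Cb$, and $a\asymp b$ means $a\preceq b\preceq a$. Constants are absolute in Sections 2–4 and depend only on $\alpha$ in the proof of Theorem 2. Elsewhere they may also depend on the set or curve and on $\beta$.

Section 2 collects the facts on Cauchy transforms needed in Section 3, where the localized polynomials are constructed. Theorems 1 and 2 are proved in Sections 4 and 5. Section 6 contains the estimates for conformal mappings used to prove Theorems 3 and 4 in Sections 7 and 8.

## 2. Auxiliary Results about Cauchy Transforms

For a compactly supported complex measure $\nu$ with total variation $\|\nu\|$, put
$$\mathcal C\nu(\zeta):=\int\frac{d\nu(z)}{z-\zeta}\qquad(\zeta\notin\operatorname{supp}\nu).$$
We need three properties of the analytic capacity $\gamma$ of compact sets. The first is classical. The other two are due to Tolsa [18]; see [19, Proposition 4.16, Theorem 6.1, Corollary 6.3] or the summary in [7, Section 2.1].

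(i) If $S$ is a continuum, then $\gamma(S)\ge\frac14\operatorname{diam}S$.

(ii) $\gamma(S_1\cup S_2)\preceq\gamma(S_1)+\gamma(S_2)$.

(iii) If $S\cap\operatorname{supp}\nu=\emptyset$ and $|\mathcal C\nu|\ge\lambda>0$ on $S$, then $\gamma(S)\preceq\|\nu\|/\lambda$.

**Lemma 1.** *If a continuum $S$ does not meet the supports of $\nu_1$ and $\nu_2$, then*
$$\min_S\big(|\mathcal C\nu_1|+|\mathcal C\nu_2|\big)\preceq\frac{\|\nu_1\|+\|\nu_2\|}{\operatorname{diam}S}.$$

**Proof.** If the minimum is $2\lambda>0$, then $S$ is the union of the compact sets $S\cap\{|\mathcal C\nu_j|\ge\lambda\}$, $j=1,2$. Apply (i)–(iii). $\square$

**Lemma 2.** *Let $v>0$ be continuous on $K$, let $w\in\mathbb C$, $k\ge0$, and*
$$\lambda:=\min\{\|vL\|_K:\ L\in\mathcal P_k,\ L(w)=1\}.$$
*There is a measure $\sigma$ on $K$ such that*
$$\int Q\,d\sigma=Q(w)\quad(Q\in\mathcal P_k),\qquad\int\frac{d|\sigma|}{v}=\frac1\lambda.\tag{2.1}$$
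*Moreover, for $P\in\mathcal P_{k+1}$ and $\zeta\notin K$,*
$$P(\zeta)-P(w)=(\zeta-w)\big[\mathcal C(P\sigma)(\zeta)-P(\zeta)\,\mathcal C\sigma(\zeta)\big].\tag{2.2}$$

**Proof.** The functional $vQ\mapsto Q(w)$ has norm $1/\lambda$ on the subspace $v\mathcal P_k$ of $C(K)$. The Hahn–Banach and Riesz theorems give (2.1). Taking $Q(z)=(P(z)-P(\zeta))/(z-\zeta)$ gives (2.2). $\square$

## 3. Localized Polynomials

We say that $L$ is *localized at $w$ on the scale $\delta$* if
$$L(w)=1,\qquad|L(z)|\preceq\frac{\delta}{\delta+|z-w|}\quad(z\in K).\tag{3.1}$$
This property is preserved when $\delta$ is increased, or is divided by an absolute constant.

**Lemma 3.** *Let $P\in\mathcal P_n$, $\|P\|_K\le1$, and*
$$\max_{|\zeta-w|\le\delta}|P(\zeta)|>2\max\{1,|P(w)|\}.$$
*Then some $L\in\mathcal P_{n-1}$ is localized at $w$ on the scale $\delta$.*

**Proof.** By the maximum principle, every component of the open set
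$$\big\{\zeta:\ |P(\zeta)|>2\max\{1,|P(w)|\}\big\}$$
is unbounded. Hence this set contains an arc $S\subset\overline{D(w,2\delta)}$ with $\operatorname{diam}S\ge\delta$. Clearly $S\cap K=\emptyset$.

Apply Lemma 2 with $k=n-1$ and $v(z)=1+|z-w|/\delta$. We must show that $\lambda\preceq1$. Dividing (2.2) by $P(\zeta)$, we obtain
$$\frac12\le2\delta\big(|\mathcal C(P\sigma)(\zeta)|+|\mathcal C\sigma(\zeta)|\big)\qquad(\zeta\in S).\tag{3.2}$$

Let $\sigma_1$ be the restriction of $\sigma$ to $\overline{D(w,4\delta)}$, and let $\sigma_2:=\sigma-\sigma_1$. If $|z-w|>4\delta$ and $\zeta\in S$, then $|z-\zeta|\ge\delta v(z)/3$. Therefore, by (2.1),
$$|\mathcal C(P\sigma_2)|+|\mathcal C\sigma_2|\le\frac6{\delta\lambda}\quad\text{on }S.$$
Also $\|P\sigma_1\|\le\|\sigma_1\|\le5/\lambda$. By Lemma 1, at some point of $S$,
$$|\mathcal C(P\sigma_1)|+|\mathcal C\sigma_1|\preceq\frac1{\delta\lambda}.$$
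At this point (3.2) gives $\lambda\preceq1$. $\square$

For $n\ge1$ let
$$M_n(w):=\max\{|P(w)|:\ P\in\mathcal P_n,\ \|P\|_K\le1\}.$$
This function is continuous, unbounded, at least $1$ everywhere, and equal to $1$ on $K$. So we may define the positive number
$$R_n(w):=\min\Big\{r\ge d(w):\ \max_{|\zeta-w|\le r}M_n(\zeta)\ge2\Big\}.$$

**Lemma 4.** *For every $w\in\mathbb C$, the space $\mathcal P_{n-1}$ contains a polynomial localized at $w$ on the scale $\rho_n(w)$, and one localized at $w$ on the scale $R_n(w)$. Moreover,*
$$\rho_{2n}(w)\preceq\frac{R_n(w)}{M_n(w)}.\tag{3.3}$$

**Proof.** There is $P\in\mathcal P_n$ with $\|P\|_K=1$, $P(w)=0$ and $P'(w)=1/\rho_n(w)$. By Cauchy's estimate,
$$\max_{|\zeta-w|\le r}|P(\zeta)|\ge r/\rho_n(w)\qquad(r>0).\tag{3.4}$$
So Lemma 3 applies with $\delta=3\rho_n(w)$.

Next let $R:=R_n(w)$. Choose $P\in\mathcal P_n$ with $\|P\|_K\le1$ and $|P|\ge2$ at some point of $\overline{D(w,R)}$. Let $\mu$ be the maximum of $|P-P(w)|$ on this disc. The disc meets $K$, so $2\mu\ge1$ and $|P(w)|\le1+\mu\le3\mu$. By the Schwarz lemma, the maximum of $|P-P(w)|$ on $\overline{D(w,10R)}$ is at least $10\mu$. The maximum of $|P|$ there is thus at least $7\mu>2\max\{1,|P(w)|\}$. So Lemma 3 applies with $\delta=10R$.

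Finally, let $L$ be the polynomial just obtained, and let $Q$ be extremal for $M_n(w)$. The polynomial $(z-w)L(z)Q(z)/Q(w)$ gives (3.3). $\square$

**Lemma 5.** *We have $\rho_n(K)<\infty$ for $n\ge2$, and $\rho_n(K)\to0$ if and only if $\mathbb C\setminus K$ is connected.*

**Proof.** Fix $z_0\in K$ and let $\Delta:=\operatorname{diam}K$. If $|w-z_0|\le2\Delta$, the polynomial $z-w$ gives $\rho_n(w)\le3\Delta$. Otherwise the polynomial $(z-w)(z-z_0)^{n-1}/(w-z_0)^{n-1}$ gives $\rho_n(w)\le3\Delta\,2^{1-n}$ for $n\ge2$.

If a bounded component of $\mathbb C\setminus K$ contains $D(w,r)$, then $\rho_n(w)\ge r$ by the maximum principle and Cauchy's estimate.

If $\mathbb C\setminus K$ is connected, Runge's theorem gives $M_n\to\infty$ off $K$. Then $R_n(w)\to0$ on $\partial K$, and (3.3) shows that $\rho_n(w)\to0$ for all $w\notin K^\circ$. The functions $\rho_n(w)$ are upper semicontinuous and decrease with $n$. By Dini's theorem the convergence is uniform on $\overline{D(z_0,2\Delta)}\setminus K^\circ$. $\square$

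## 4. Proof of Theorem 1

Put $t:=\rho_n(K)$. Extend the real part of $f$ to $\mathbb C$ by the formula $\inf_{\zeta\in K}\{\operatorname{Re}f(\zeta)+\omega(|z-\zeta|)\}$, and the imaginary part likewise. The extension $F$ has modulus of continuity at most $2\omega$. Let $F_t$ be its convolution with a standard mollifier supported in $D(0,t)$. Then
$$|F-F_t|\le2\omega(t),\qquad|\bar\partial F_t|\preceq\omega(t)/t\qquad\text{in }\mathbb C.\tag{4.1}$$
Moreover, $\bar\partial F_t=0$ outside the closed set
$$W:=\{w:\ \operatorname{dist}(w,\mathbb C\setminus K^\circ)\le t\}.$$

For each $w\in W$ there is $L_w\in\mathcal P_{n-1}$ localized at $w$ on the scale $t$. If $w\notin K^\circ$, this is Lemma 4. If $w\in K^\circ$, take $w'\notin K^\circ$ with $|w-w'|\le t$. By (3.4) at $w'$, the disc $\overline{D(w',2t)}$ contains a point where $M_n\ge2$. Hence $R_n(w)\le3t$, and Lemma 4 applies again.

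Let $G=D(0,\varrho)$ be a large disc containing $K$. For $w'$ near $w$, the polynomial $L_w/L_w(w')$ satisfies (3.1) at $w'$ with twice the constant. By compactness we may therefore take the coefficients of $L_w$ to be bounded Borel functions of $w\in W\cap\overline G$.

The kernel
$$k(w,z):=\frac{1-L_w(z)^2}{w-z}$$
belongs to $\mathcal P_{2n}$ as a function of $z$. For $z\in K$, $z\ne w$, it satisfies
$$\Big|\frac1{w-z}-k(w,z)\Big|\preceq\frac{t^2}{|w-z|\,(t+|w-z|)^2}.$$
Define $p\in\mathcal P_{2n}$ by
$$p(z):=\frac1{2\pi i}\int_{\partial G}F_t(w)k(w,z)\,dw-\frac1\pi\iint_{G\cap W}\bar\partial F_t(w)\,k(w,z)\,dA(w).$$
With $1/(w-z)$ in place of $k$, the right-hand side equals $F_t(z)$ by the Cauchy–Green formula. So, for $z\in K$ and large $\varrho$,
$$|F_t(z)-p(z)|\preceq\frac{t^2}{\varrho^2}\max_{\partial G}|F_t|+\frac{\omega(t)}t\int_0^\infty\frac{t^2\,dr}{(t+r)^2}.$$
The second term equals $\omega(t)$. The first tends to zero as $\varrho\to\infty$, because $F_t(w)=O(|w|)$. Together with (4.1), this proves (1.2). $\square$

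## 5. Proof of Theorem 2

Take any $t>0$ with $t^\alpha>E_n(H^\alpha,K)$, and any $w\in\mathbb C$. It suffices to prove that
$$\rho_{(4m+2)n}(w)\preceq t.\tag{5.1}$$

Suppose that $|h|\le1$ and that $h$ has Lipschitz constant at most $1/r$. Then $r^\alpha h/2\in H^\alpha(K)$, since $K^\circ=\emptyset$. Hence there is $p\in\mathcal P_n$ with
$$\|h-p\|_K\le2(t/r)^\alpha.\tag{5.2}$$

Let $R:=R_n(w)$, and let $L\in\mathcal P_{n-1}$ be localized at $w$ on the scale $R$. If $R\le t$, the polynomial $(z-w)L(z)$ proves (5.1). So assume $R>t$, and set $K_0:=K\cap\overline{D(w,R/20)}$.

We first show that, if $K_0\neq\emptyset$, then
$$\operatorname{diam}K_0\preceq t.\tag{5.3}$$
In this case $R>d(w)$, so $M_n\le2$ on $\overline{D(w,R)}$ by the minimality of $R$. Thus every $p\in\mathcal P_n$ satisfies
$$|p'|\le\frac{40}{19R}\|p\|_K\quad\text{on }\overline{D(w,R/20)}.$$
Let $z_1,z_2\in K_0$ and $r:=|z_1-z_2|\in(0,R/10]$. Apply (5.2) to $h(z)=\max\{0,1-|z-z_1|/r\}$. With $\eta:=2(t/r)^\alpha$ we get
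$$1-2\eta\le|p(z_1)-p(z_2)|\le\tfrac4{19}(1+\eta).$$
Hence $\eta>1/3$, that is, $r<6^{1/\alpha}t$. This is (5.3).

Now apply (5.2) with $r:=R/20$ to
$$h(z):=\frac{r\,(\bar z-\bar w)}{\max\{r,|z-w|\}^2},$$
and put $q(z):=1-(z-w)p(z)/r$. Then $q(w)=1$ and $|q|\preceq1$ on $K_0$. On $K\setminus K_0$ we have $h(z)=r/(z-w)$, and so
$$|q(z)|\preceq(t/R)^\alpha\,|z-w|/R .$$
Consequently $qL\in\mathcal P_{2n}$ satisfies $|qL|\preceq1$ on $K_0$ and $|qL|\preceq(t/R)^\alpha$ on $K\setminus K_0$.

Let $Q:=L\cdot(qL)^m\in\mathcal P_{(2m+1)n-1}$. Since $m\alpha\ge1$ and $t<R$,
$$Q(w)=1,\qquad|Q|\preceq1\ \text{ on }K_0,\qquad|Q(z)|\preceq\frac t{|z-w|}\ \text{ on }K\setminus K_0.$$
If $K_0=\emptyset$ or $d(w)\le t$, then by (5.3) the polynomial $(z-w)Q(z)$ proves (5.1).

Otherwise let $z_0\in K_0$ satisfy $|w-z_0|=d(w)>t$, and take
$$P(z):=(z-w)\,Q(z)^2\,\frac{z-z_0}{w-z_0}\in\mathcal P_{(4m+2)n}.$$
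Then $P(w)=0$ and $P'(w)=1$. On $K_0$ we have $|z-w|\preceq d(w)$ and $|z-z_0|\preceq t$, so $|P|\preceq t$. On $K\setminus K_0$ we have $|z-z_0|\le2|z-w|$, so $|P|\preceq t^2/d(w)<t$. This proves (5.1). $\square$

**Verification of Example 2.** Let $g$ be the Green function with pole at $\infty$, extended by zero to $K$. Then $g\circ T=2g$ and $g(z)=\log^+|z|+O(1)$. Testing with $T_k$ and with $1$ gives $M_{2^k}(w)\succeq e^{2^kg(w)}$. Since $|T'|\asymp1$ on $K$, we have $\lambda_{k+1}\asymp\lambda_k$. By Theorems 1 and 2 it is enough to show that
$$\rho_{2^{k+1}}(K)\preceq1/\lambda_k\preceq\rho_{2^k}(K).$$

Choose $\varepsilon>0$ so that the critical orbit avoids the $2\varepsilon$-neighbourhood of $K$. All inverse branches of the iterates are then univalent in the discs $D(a,2\varepsilon)$, $a\in K$.

For $z\in K$, Koebe's theorem shows that $T_k$ maps $D(z,\varepsilon/(4|T_k'(z)|))$ into $D(T_k(z),\varepsilon)$. Thus $g\preceq2^{-k}$ on the first disc. The Bernstein–Walsh and Cauchy inequalities now give $\rho_{2^k}(z)\succeq1/|T_k'(z)|$, which is the lower bound.

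For $w\in\mathbb C$, let $j\le k$ be the largest index with $d(T_j(w))\le\varepsilon$, or $j=0$ if there is none. By the distortion theorem, $|T_j'(w)|\succeq\lambda_j$. Multiplying $(T_j-T_j(w))/T_j'(w)$ by the normalized extremal polynomial for $M_{2^k}(w)$, we obtain
$$\rho_{2^{k+1}}(w)\preceq\lambda_j^{-1}e^{-(2^k-2^j)g(w)}.$$
If $j<k$, then $2^{j+1}g(w)\succeq1$, so the exponential factor is at most $\exp(-c\,2^{k-j})$. Since $\lambda_k\le C^{k-j}\lambda_j$, the upper bound follows. $\square$

## 6. Auxiliary Results about Conformal Mappings

Let $\mathbb D_+$ and $\mathbb D_-$ be the interior and the exterior of the unit circle $\mathbb T$. If $\psi$ maps $\mathbb D_\pm$ conformally onto $\Omega$ (fixing $\infty$ in the exterior case), Koebe's one-quarter theorem gives
$$\operatorname{dist}(\psi(\tau),\partial\Omega)\asymp\big||\tau|-1\big|\,|\psi'(\tau)|.\tag{6.1}$$

We also use the following form of the maximum principle. Let $H$ be analytic for $R<|\tau|<\infty$, except for a simple pole at $\tau_0$ with residue $a$. Suppose that $H(\tau)=O(|\tau|^k)$ at infinity, $k\in\mathbb Z$, and that $\limsup_{|\tau|\to R}|H(\tau)|\le B$. Then
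$$|a|\le B\Big(\frac{|\tau_0|}R\Big)^k\,\frac{|\tau_0|^2-R^2}R.\tag{6.2}$$
To see this, multiply $H$ by $(R/\tau)^kR(\tau-\tau_0)/(R^2-\bar\tau_0\tau)$ and evaluate at $\tau_0$.

**Lemma 6.** *If $K$ is a continuum with connected complement, then*
$$M_n(\Psi(\tau_0))\ge\tfrac1{16}|\tau_0|^{n/2}\qquad(|\tau_0|>1).$$

**Proof.** Let $w=\Psi(\tau_0)$ and $R=|\tau_0|^{1/2}$. Take $\sigma$ from Lemma 2 with $v=1$ and $k=n$, and let $\nu$ be $\sigma$ minus the unit mass at $w$. Then $\nu$ annihilates $\mathcal P_n$, and $\|\nu\|\le2M_n(w)$.

The function $H:=(\mathcal C\nu\circ\Psi)\Psi'$ has residue $1$ at $\tau_0$ and is $O(|\tau|^{-n-2})$ at infinity. For $|\tau|=R$, the image of $D(\tau,R-1)$ under $\Psi$ omits $K\cup\{w\}$. Koebe's theorem therefore gives $|H(\tau)|\le4\|\nu\|/(R-1)$. By (6.2),
$$1\le8M_n(w)(R+1)R^{-n-1}\le16M_n(w)R^{-n}.\qquad\square$$

For a Jordan curve $\Gamma$, let $\psi_\pm:\mathbb D_\pm\to\Omega_\pm$ be the conformal mappings onto its interior and exterior, with $\psi_-(\infty)=\infty$.

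In the rest of this section $\Gamma$ is chord-arc, of length $2\pi$. Then $\psi_\pm$ extend to quasiconformal mappings of the plane (see [16]). In particular, they are quasisymmetric and locally bi-Hölder. For $\tau\in\mathbb T$ and $z=\psi_\pm(\tau)$, the function
$$u(w):=\log\frac{\psi_\pm(w)-z}{w-\tau}$$
is analytic in $\mathbb D_\pm$, including $\infty$ in the exterior case. For $|w|\le3$ it satisfies
$$|\operatorname{Re}u(w)|\preceq1+\big|\log|w-\tau|\big|.\tag{6.3}$$
Put
$$U_\varepsilon:=\{w\in\mathbb D_\pm:\ \varepsilon<|w-\tau|<1\},\qquad I_\pm(z,\varepsilon):=\iint_{U_\varepsilon}|u'|^2\,dA.$$
The Dirichlet integral of $u$ over all of $\mathbb D_\pm$ equals $I_\pm(z,0)+O(1)$.

The next lemma is a length–area identity of the kind used in the angular derivative problem; compare [17] and [10, Chapter V].

**Lemma 7.** *Let $0<\varepsilon\le1/2$ and $\delta:=|\psi_\pm((1\mp\varepsilon)\tau)-z|$. Then, uniformly in $\tau$ and $\varepsilon$,*
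$$\pi\log|\psi_\pm'((1\mp\varepsilon)\tau)|=I_\pm(z,\varepsilon)\mp X(z,\delta)+O(1).\tag{6.4}$$

**Proof.** Write $\log|\psi_\pm-z|=\ell+h$, where $\ell(w)=\log|w-\tau|$ and $h=\operatorname{Re}u$. We compute Dirichlet integrals over $U_\varepsilon$.

By quasisymmetry, $\psi_\pm(U_\varepsilon)$ contains $\Omega_\pm\cap\{C\delta<|x-z|<c\}$ and is contained in $\Omega_\pm\cap\{c\delta<|x-z|<C\}$. Hence
$$\iint|\nabla(\ell+h)|^2dA=\iint_{\psi_\pm(U_\varepsilon)}\frac{dA(x)}{|x-z|^2}=\pi\log\frac1\delta\pm X(z,\delta)+O(1).$$
Also
$$\iint|\nabla\ell|^2dA=\pi\log\frac1\varepsilon+O(1),\qquad\iint|\nabla h|^2dA=I_\pm(z,\varepsilon).$$

By Green's formula, $\iint\nabla\ell\cdot\nabla h\,dA=\int_{\partial U_\varepsilon}h\,\partial_n\ell\,|dw|$. The normal derivative is $\pm1/2$ on $\mathbb T$ and $1$ on the outer arc. By (6.3), these parts contribute $O(1)$. The inner arc has length $\varepsilon(\pi+O(\varepsilon))$. On it $\partial_n\ell=-1/\varepsilon$ and, by quasisymmetry, $h=\log(\delta/\varepsilon)+O(1)$. Thus
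$$\iint\nabla\ell\cdot\nabla h\,dA=-\pi\log\frac\delta\varepsilon+O(1).$$

Combining these formulas, we see that $\pi\log(\delta/\varepsilon)$ equals the right-hand side of (6.4). Finally, $|\psi_\pm'((1\mp\varepsilon)\tau)|\asymp\delta/\varepsilon$ by (6.1) and quasisymmetry. $\square$

**Lemma 8.** *Uniformly in $z\in\Gamma$, with infinite values allowed,*
$$1+I_\pm(z,0)\asymp1+\kappa^2(z).$$

**Proof.** For functions on $\mathbb R/2\pi\mathbb Z$, with $|s-t|$ the distance on this circle, write
$$[f]^2:=\iint\frac{|f(s)-f(t)|^2}{|s-t|^2}\,ds\,dt.$$
Let $\xi$ be the positively oriented arclength parametrization of $\Gamma$ with $\xi(0)=z$. Choose $\Lambda\ge2$ so that $|s-t|\le\Lambda|\xi(s)-\xi(t)|$. Fix a continuous branch of $\arg(x-z)$ on $\overline{\Omega_+}\setminus\{z\}$, and define periodic functions by
$$a(s):=\arg(\xi(s)-z)-\frac s2\quad(0<s<2\pi),\qquad b:=e^{2ia}.$$

*Step 1: $1+I_\pm(z,0)\asymp1+[a]^2$.* Write $\psi_\pm(\tau e^{it})=\xi(k(t))$, where $k$ is a quasisymmetric homeomorphism of the circle with $k(0)=0$. Then
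$$\operatorname{Im}u(\tau e^{it})=a(k(t))+\tfrac12(k(t)-t)+\text{const}.$$
By (6.3), $u$ belongs to the Hardy class $H^2$. So, by the Douglas formula, its Dirichlet integral is comparable to $[\operatorname{Im}u]^2$.

Quasisymmetric changes of variable preserve $[\,\cdot\,]$ up to constants [14], so $[a\circ k]\asymp[a]$. The periodic function $\varphi(t)=k(t)-t$ is Hölder continuous of some order $\eta_0>0$ and has variation at most $4\pi$. Hence
$$\int|\varphi(t+y)-\varphi(t)|^2dt\preceq|y|^{1+\eta_0},$$
and $[\varphi]\preceq1$. This proves Step 1.

*Step 2: $1+\kappa^2(z)\asymp1+[b]^2$.* By the law of sines,
$$\kappa(\xi(s),\xi(t),z)=\frac{|e^{is}b(s)-e^{it}b(t)|}{|\xi(s)-\xi(t)|}.$$
The claim follows from the chord-arc condition.

Since $[b]\le2[a]$, it remains to prove that $[a]^2\preceq1+[b]^2$.

*Step 3: a local comparison.* For almost every $s\in[-\pi,\pi]$ we have $|a'(s)|\preceq1/|s|$.

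Let $r$ be small, and consider the component of $\Omega_+\cap D(z,r)$ adjacent to $z$. Its boundary contains a circular crosscut of $\Omega_+$ which separates $z$ from $\xi(\pi)$. This crosscut runs counterclockwise from $\xi(s_r)$ to $\xi(-s_r')$, where $r\le s_r,s_r'\le\Lambda r$. By the chord-arc condition, its angular measure $\theta_r$ lies in $[2/\Lambda,\,2\pi-2/\Lambda]$. Therefore, for small $r$,
$$|a(-s_r')-a(s_r)|=|\theta_r-\pi+O(r)|\le\pi-1/\Lambda.\tag{6.5}$$

Fix a large $j_0$, depending only on $\Gamma$. For $j\ge j_0$ put
$$Y_j:=\{2^{-j-1}\le|s|\le\Lambda2^{-j}\},\qquad e_j(f):=\iint_{Y_j\times Y_j}\frac{|f(s)-f(t)|^2}{|s-t|^2}\,ds\,dt.$$
We claim that
$$e_j(a)\preceq e_j(b).\tag{6.6}$$

On each of the two intervals forming $Y_j$, the functions $a$ and $b$ have Lipschitz constants $\preceq2^j$. Together with (6.5) for $r=2^{-j}$, this gives $e_j(a)\preceq1$. So we may assume that $e_j(b)$ is as small as we please.

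Let $\eta$ be the oscillation of $b$ on $Y_j$. The Lipschitz bound gives $e_j(b)\succeq\eta^4$, so $\eta$ is small. By continuity, $a$ varies by $O(\eta)$ on each of the two intervals. The difference in (6.5) is within $O(\eta)$ of a multiple of $\pi$, and by (6.5) this multiple is $0$. Thus $a$ has small oscillation on all of $Y_j$. Hence $|a(s)-a(t)|\preceq|b(s)-b(t)|$ there, and (6.6) follows.

*Step 4: summation.* Write $e_j=e_j(a)$, and let $a_j$ be the mean of $a$ on $Y_j$. Since consecutive sets $Y_j$ overlap in a fixed proportion,
$$\int_{Y_j}|a-a_j|^2ds\preceq2^{-j}e_j,\qquad|a_j-a_{j+1}|^2\preceq e_j+e_{j+1}.$$
Let $Z_j:=\{2^{-j-1}<|s|\le2^{-j}\}$ and $j_0\le i\le j$. If $j-i\le1$, then $Z_i\times Z_j$ contributes at most $e_j$ to $[a]^2$. If $j-i\ge2$, then $|s-t|\asymp2^{-i}$ on this set, and its contribution is
$$\preceq2^{i-j}(j-i)\sum_{l=i}^je_l.$$
Pairs with one point outside $[-2^{-j_0},2^{-j_0}]$ contribute $O(1)$, by the bound on $a'$. Summing and using (6.6), we obtain
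$$[a]^2\preceq1+\sum_je_j(b)\preceq1+[b]^2,$$
because the sets $Y_j$ have bounded overlap. $\square$

## 7. Proof of Theorem 3

Suppose first that $\Psi$ is Hölder continuous of order $\beta$. It extends continuously to $\mathbb T$, and every $w\notin K^\circ$ has the form $w=\Psi(\tau)$ with $|\tau|\ge1$.

For $n\ge4$ put $\tau':=e^{8/n}\tau$ and $x:=\log|\tau'|$. By Lemma 6, $M_n(\Psi(\tau'))>2$. Since $\Psi(\tau/|\tau|)\in K$,
$$R_n(w)\le|w-\Psi(\tau')|+|w-\Psi(\tau/|\tau|)|\preceq x^\beta e^x.$$
By (3.3) and Lemma 6,
$$\rho_{2n}(w)\preceq x^\beta e^xe^{-nx/2}\le x^\beta e^{-nx/4}\preceq n^{-\beta}.$$
Theorem 1 now gives both asserted estimates.

Conversely, suppose that $E_n(H^\alpha,K)\preceq n^{-\alpha\beta}$. Let $1<|\tau_0|<2$, and put
$$s:=|\tau_0|-1,\qquad w:=\Psi(\tau_0),\qquad d:=d(w),\qquad n:=\lceil1/s\rceil.$$
For $f(z)=1/(z-w)$ we have $d^{1+\alpha}f/2\in H^\alpha(K)$. Hence
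$$E_n(f,K)\preceq d^{-1-\alpha}s^{\alpha\beta}.$$
Let $p$ be the polynomial of best approximation to $f$. Apply (6.2) to $H=(f-p)\circ\Psi$ with $R=1$ and $k=n$. The residue is $1/\Psi'(\tau_0)$, and $|\tau_0|^n\le e^2$. With (6.1), this gives
$$\frac1d\asymp\frac1{s|\Psi'(\tau_0)|}\preceq E_n(f,K).$$
It follows that $d\preceq s^\beta$, that is, $|\Psi'(\tau_0)|\preceq(|\tau_0|-1)^{\beta-1}$. By the Hardy–Littlewood theorem, $\Psi$ is Hölder continuous of order $\beta$. $\square$

## 8. Proof of Theorem 4

For an arc $K$, let $g_K:=\log|\Psi^{-1}|$ be its Green function, extended by zero to $K$. By Theorem 3 and (6.1), $K$ is a Jackson arc if and only if
$$d(x)\preceq g_K(x)\quad\text{for all }x\text{ near }K.\tag{8.1}$$

**(a) implies (b).** Let $J\subset\mathbb T$ be a closed arc lying in the interior of a larger closed arc $J'\ne\mathbb T$, and put $K:=\psi_\pm(J')$. The harmonic function $g_K\circ\psi_\pm$ vanishes continuously on $J'$. By the reflection principle it is $O(||\tau|-1|)$ near $J$. Then (8.1) gives $\operatorname{dist}(\psi_\pm(\tau),\Gamma)\preceq||\tau|-1|$ near $J$. By (6.1), $\psi_\pm'$ is bounded near $J$. Two such arcs $J$ cover $\mathbb T$.

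**(b) implies (a).** Let $K$ be a subarc of $\Gamma$. By Harnack's inequality, $g_K(\psi_+(\tau))\succeq1-|\tau|$. By the maximum principle, $g_K(\psi_-(\tau))\ge\log|\tau|$.

Let $x\notin K$ be close to $K$, and write $x=\psi_\pm(\tau)$ with $\tau\in\overline{\mathbb D_\pm}$. Move $\tau$ radially away from $\mathbb T$ by $c\,d(x)$, where $c$ is a small constant. Since $\psi_\pm'$ is bounded, we reach a point $x'$ with
$$|x'-x|\le d(x)/2,\qquad g_K(x')\succeq d(x).$$
Harnack's inequality in $D(x,d(x))$ now gives (8.1).

**(b) implies that $\Gamma$ is chord-arc.** Let $\mu_\pm$ be the harmonic measures of $\Omega_\pm$ at $\psi_+(0)$ and $\infty$. By (b), $\Gamma$ is rectifiable and arclength is at most a constant multiple of each $\mu_\pm$. Thus $\mu_\pm(D(z,r))\succeq r$ for $z\in\Gamma$ and small $r$.

For every Jordan curve, the inequality of Bishop, Carleson, Garnett and Jones [5] states that
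$$\mu_+(D(z,r))\,\mu_-(D(z,r))\preceq r^2\qquad(z\in\Gamma).$$
Therefore $\mu_\pm(D(z,r))\preceq r$.

Let $x=\psi_\pm(\tau)$ be at a small distance $d$ from $\Gamma$, and let $z\in\Gamma$ be a nearest point. By Beurling's projection theorem [10], the harmonic measure of $\Gamma\cap D(z,2d)$ at $x$ is $\succeq1$. The Poisson kernel at $\tau$ is $\preceq1/||\tau|-1|$. Hence
$$\big||\tau|-1\big|\preceq\mu_\pm(D(z,2d))\preceq d.$$
By (6.1), $|\psi_\pm'|\asymp1$ throughout $\mathbb D_\pm$.

Now let $x,y\in\Gamma$. Each component of $[x,y]\setminus\Gamma$ is a crosscut of $\Omega_+$ or $\Omega_-$, and its preimage has comparable length. So its endpoints are joined by a subarc of $\Gamma$ of length at most a constant times that of the crosscut. Replacing all the components by these subarcs, we obtain a path in $\Gamma$ from $x$ to $y$ of length $\preceq|x-y|$.

**For chord-arc curves, (b) is equivalent to (1.4).** Both conditions are invariant under dilations, so we may assume that $\Gamma$ has length $2\pi$. If (1.4) holds, Lemmas 8 and 7 give (b).

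Conversely, assume (b). By Lemma 7, for both choices of sign,
$$I_\pm(z,\varepsilon)\mp X(z,\delta)\le C.\tag{8.2}$$
For each sign, $\delta$ depends continuously on $\varepsilon$ and takes all values in an interval $(0,c)$ independent of $z$. Since $I_\pm\ge0$, the two inequalities (8.2) bound $X(z,\delta)$ from below and from above for $\delta<c$. For $\delta\ge c$ the bound is trivial.

Letting $\varepsilon\to0$ in (8.2), we now see that $I_\pm(z,0)$ is bounded. By Lemma 8, so is $\kappa^2(z)$. This proves (1.4). $\square$
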